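\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amssymb}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Lemma}[Proposition]{Lemma}

\newcommand{\proof}{\noindent {\bf Proof: }}
\newcommand{\qed}{\hfill $\square$\medskip}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathbb V}
\newcommand{\M}{\mathbb M}
\newcommand{\B}{\mathbb B}
\newcommand{\Bp}{\mathbb B_{\rm dR}^+}
\newcommand{\bp}{B_{\rm dR}^+}
\newcommand{\OO}{\mathcal O}
\newcommand{\Oh}{\widehat{\mathcal O}}
\newcommand{\F}{\mathcal F}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\FF}{\mathrm{FF}}
\newcommand{\pet}{\textrm{\scriptsize pro\'et}}
\newcommand{\bH}{\mathbf H}
\newcommand{\bG}{\mathbf G}
\newcommand{\bU}{\mathbf U}
\newcommand{\h}{\mathfrak h}

\begin{document}

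\title{Period domains and local systems on simply connected
$p$-adic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper shows that $p$-adic period domains account for all
$\Qp$-local systems on simply connected smooth projective varieties. It
also determines the monodromy groups that occur on the projective line.

Period domains are cut out of flag varieties by a semistability
condition. Over a finite field their cohomology was computed by Orlik
\cite{O}. Over a $p$-adic field they have a further feature, foreseen by
Rapoport and Zink \cite{RZ}: an open part, the admissible locus, carries
a $\Qp$-local system (cf.\ \cite{DOR}). This local system usually has no
$\Zp$-lattice, so it can be non-trivial on a variety without finite
coverings. The basic example is the Gross--Hopkins local system on
$\PP^{n-1}$ \cite{GH}, whose monodromy group is $SL_n(\Qp)$ by de Jong
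\cite{dJ}. We ask whether there are local systems of any other origin.

Let $C$ be a complete algebraically closed extension of $\Qp$. All
varieties are connected, and we identify them with their analytic spaces.
A variety is {\it simply connected} if its algebraic \'etale fundamental
group is trivial. A {\it local system} on a variety $X$ is a pro-\'etale
$\Qp$-local system of finite rank. Equivalently, it is a continuous
representation of de Jong's fundamental group $\pi_1^{\rm dJ}(X,x_0)$,
where $x_0\in X(C)$ (\cite{dJ} Thm.~4.2, \cite{KL} \S\S 8.4, 9.1). A
{\it framing} of a local system $\V$ is an isomorphism
$\Qp^n\cong\V_{x_0}$. The {\it monodromy group} of a framed local system
is the closure of the image of $\pi_1^{\rm dJ}(X,x_0)$ in $GL_n(\Qp)$.

Let $\Gr_n$ be the $\bp$-Grassmannian over $C$. It parametrizes
$\Bp$-lattices $\Lambda\subset\B_{\rm dR}^n$, and we write $o$ for the
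standard lattice. Each $\Lambda$ defines a modification
$\mathcal E_\Lambda$ of the trivial bundle of rank $n$ on the
Fargues--Fontaine curve. The {\it period domain}
$$\Gr_n^a\subset \Gr_n$$
is the open locus where $\mathcal E_\Lambda$ is semistable of degree $0$.
It carries a local system $\mathbb U$ with $\mathbb U_o=\Qp^n$. Every
admissible Rapoport--Zink period domain for $GL_n$ and a minuscule
cocharacter embeds into $\Gr_n^a$, compatibly with the local systems. By a
morphism $X\to\Gr_n^a$ we mean a morphism of v-sheaves over $C$.

\begin{Theorem}
Let $X$ be a simply connected smooth projective variety over $C$ and let
$x_0\in X(C)$. Then $f\mapsto f^*\mathbb U$ is a bijection
$$\left\{\begin{array}{c}\mbox{morphisms } f:X\to\Gr_n^a\\
\mbox{with } f(x_0)=o\end{array}\right\}\longrightarrow
\left\{\begin{array}{c}\mbox{framed local systems of rank $n$}\\
\mbox{on $X$, up to isomorphism}\end{array}\right\}.$$
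\end{Theorem}

Thus every local system on $X$ has a period map. It need not be de Rham,
or be defined over a discretely valued field. Simple connectedness is
necessary: if $g:Y\to X$ is a connected finite \'etale covering of degree
$>1$, then $g_*\Qp\otimes\B_{\rm dR}$ has only a one-dimensional space of
sections, so $g_*\Qp$ is not a pullback of $\mathbb U$.

Over a $p$-adic field we obtain the following constancy statement. Here
$B_e=B_{\rm cris}^{\varphi=1}$.

\begin{Corollary}
Let $X$ be a geometrically simply connected smooth projective variety over
a finite extension $K$ of $\Qp$, and let $\V$ be a local system on $X$.
Let $K'/K$ be finite and $x_0,x\in X(K')$. Then
$$\V_{x_0}\otimes B_e\cong\V_x\otimes B_e$$
as semilinear representations of ${\rm Gal}(\overline K/K')$. In
particular, if $\V_{x_0}$ is crystalline, semistable or de Rham, then so
is $\V_x$, and the two have isomorphic Weil--Deligne representations.
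\end{Corollary}

Our second theorem solves the inverse problem for linear representations
of $\pi_1^{\rm dJ}(\PP^1)$. For a linear algebraic group $\bH$ over $\Qp$
let $\bH(\Qp)^+$ be the subgroup generated by the unipotent elements of
$\bH(\Qp)$.

\begin{Theorem}
For a closed subgroup $H\subset GL_n(\Qp)$ the following are equivalent.

\noindent (i) $H$ is the monodromy group of a framed local system on
$\PP^1_C$.

\noindent (ii) $H$ has no proper open normal subgroup.

\noindent (iii) $H=\bH(\Qp)^+$ for a connected perfect algebraic subgroup
$\bH\subset GL_n$ without anisotropic simple quotients.
\end{Theorem}

This has the shape of Abhyankar's conjecture for the affine line in
characteristic $p$: the absence of one kind of quotient is the only
obstruction. For example, the $\Qp$-points of the split groups $G_2$, $F_4$
and $E_8$ occur, although these groups have no non-trivial minuscule
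cocharacters. So do $SL_m(\Qp)\ltimes\Qp^m$ for $m\geq2$ and all finite
products of such groups.

The group $\pi_1^{\rm dJ}$ has been studied through period maps and
explicit coverings by de Jong \cite{dJ}, Andr\'e \cite{A} and Howe
\cite{Ho}. Period maps for local systems with a given $p$-adic Hodge
structure are treated by Howe and Klevdal \cite{HK}. The propagation of the
de Rham property in Corollary 1.2 holds on any connected variety, by Liu and
Zhu \cite{LZ}. Theorem 1.1 is an analogue of Gieseker's conjecture on
stratified bundles, proved by Esnault and Mehta \cite{EM}, and of de Jong's
conjecture on isocrystals (cf.\ \cite{ES}). As in \cite{ES}, we make a
reduction semistable by the method of Langton \cite{La}.

The proof of Theorem 1.1 has two steps. In \S 3 we show that every
$\Bp$-local system on $X$ becomes trivial over $\B_{\rm dR}$. For nilpotent
Higgs fields this is within reach of the Riemann--Hilbert correspondences of
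\cite{LZ}, \cite{GMW}, \cite{LMNQ}. We do not know nilpotence in advance,
and use Heuer's $p$-adic Simpson correspondence instead. In \S 4 we extend
the trivialization over the Fargues--Fontaine curve and show that it has no
other poles. Theorem 1.3 is proved in \S 5 by moving the Gross--Hopkins line
inside the period domain.

\section{Period domains, local systems and Higgs bundles}

This section fixes notation and states the three main results that we use.

Fix a compatible system $\epsilon$ of $p$-power roots of unity and put
$t=\log[\epsilon]$. We use $\epsilon$ to trivialize Tate twists. For an
affinoid perfectoid space $S$ over $C$ let $\FF_S=\mathcal Y_S/\varphi^{\mathbb Z}$
be the relative Fargues--Fontaine curve. The zero locus of $t$ in
$\mathcal Y_S$ is the Frobenius orbit of the divisor $\infty$ given by $S$.
For a compact interval of radii $I$ with rational endpoints, let $\B_I(S)$ be
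the ring of functions on the corresponding part of $\mathcal Y_S$. We only
consider intervals that contain the radius of $\infty$.

The ring $B_I=\B_I(C)$ is a principal ideal domain. Its maximal ideals $y$
are generated by primitive elements $\xi_y$ of degree one, and the residue
fields $C_y$ are untilts of $C^\flat$ \cite{FF}. The sheaf $\B_I$ has no
$\xi_y$-torsion. Put
$$\Oh_y=\B_I/\xi_y .$$
Its value on ${\rm Spa}(R,R^+)$ is the perfectoid $C_y$-algebra $R_y$ with
tilt $R^\flat$. For $y=\infty$ we get the completed structure sheaf $\Oh$,
and the $\xi_\infty$-adic completion of $\B_I$ is $\Bp$. All cohomology of
these sheaves is pro-\'etale cohomology.

For a vector bundle on $\FF_S$, the locus in $S$ where it is semistable of
degree $0$ is open. The functor $\V\mapsto\V\otimes\OO$ identifies local
systems on $S$ with the bundles for which this locus is all of $S$
(\cite{KL}, cf.\ \cite{SW} Lecture 22). By Beauville--Laszlo gluing, a
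morphism $f:X\to\Gr_n^a$ is therefore the same as a local system $\V$ on $X$
together with isomorphisms
\begin{equation}
\alpha_I:\B_I[1/t]^n\stackrel{\sim}{\longrightarrow}\V\otimes\B_I[1/t]
\end{equation}
that are compatible with restriction in $I$ and with $\varphi$. Here
$\V=f^*\mathbb U$, and the lattice is $\Lambda=\alpha^{-1}(\V\otimes\Bp)$.
We have $f(x_0)=o$ if and only if the fibre of $\alpha$ at $x_0$ is induced
by a framing.

\begin{Theorem} {\rm (\cite{ALM} \S 1.2, \cite{LNRZ})}
Let $\V$ be a local system on a smooth proper variety $X$ over $C$. Then
$R\Gamma(X,\V\otimes\B_I)$ is a perfect complex of $B_I$-modules.
\end{Theorem}

We also use Scholze's comparison isomorphism (\cite{S2} Thm.~5.1) for smooth
proper $X$,
\begin{equation}
H^*(X,\Zp)\otimes_{\Zp}C\cong H^*(X,\Oh).
\end{equation}
In particular $H^0(X,\Bp)=\bp$.

A Higgs bundle is a vector bundle $E$ with a linear map
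$\theta:E\to E\otimes\Omega^1$ such that $\theta\wedge\theta=0$. It is
{\it trivial} if it is a sum of copies of ${\bf 1}=(\OO,0)$. Choose an
exponential for $C$ in the sense of \cite{He}, and a section of the ring
homomorphism $\bp/t^2\to C$. The section exists because $C$ has
characteristic $0$, and it need not be continuous. Algebraic base change
along it lifts all projective varieties over $C$, and all morphisms between
them, to $\bp/t^2$. Together with GAGA, Heuer's theorem then reads as
follows.

\begin{Theorem} {\rm (Heuer, \cite{He} Thm.~1.1 and \S 5)}
For smooth projective $X$ over $C$ there is an exact tensor equivalence
$$\mathcal S:\{\mbox{finite locally free $\Oh$-modules on $X_{\pet}$}\}
\longrightarrow\{\mbox{Higgs bundles on $X$}\}$$
with exact inverse. It commutes with pullback, and
$\mathcal S(E\otimes\Oh)=(E,0)$ for a vector bundle $E$ on $X$.
\end{Theorem}

Semistability of a Higgs bundle means slope semistability for a fixed ample
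class, tested on $\theta$-stable subsheaves.

\begin{Theorem} {\rm (Simpson)}
Let $(E,\theta)$ be a semistable Higgs bundle on a smooth projective variety
$X$ over $C$, with $c_1(E)=0$ in rational cohomology.

\noindent (i) If $X$ is a surface, then $c_2(E)\geq0$.

\noindent (ii) If $X$ is simply connected and $c_2(E)=0$ in rational
cohomology, then $(E,\theta)$ is trivial.
\end{Theorem}

By the Lefschetz principle these are statements over $\mathbb C$. Part (i) is
Bogomolov's inequality (\cite{Si1} Prop.~3.4, cf.\ \cite{L}). Part (ii)
follows from \cite{Si2} Cor.~3.10, because a finitely generated group without
finite quotients has only trivial finite-dimensional representations, by
Malcev's theorem.

\section{The semistable lattice}

A {\it $\Bp$-local system} is a finite locally free $\Bp$-module on
$X_{\pet}$. This section proves the following result.

\begin{Theorem}
Let $\M$ be a $\Bp$-local system on a simply connected smooth projective
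variety $X$ over $C$. Then $\M[1/t]$ is a free $\B_{\rm dR}$-module.
\end{Theorem}

The proof needs three lemmas. The first one says that a bundle which lifts
has no Chern classes.

\begin{Lemma}
Let $X$ be smooth and projective. Let $\F$ be a finite locally free
$\Oh$-module which lifts to a locally free $\Bp/t^2$-module, and put
$(E,\theta)=\mathcal S(\F)$. Then ${\rm ch}_k(E)=0$ in $H^{2k}(X,\Qp)$ for all
$k\geq1$.
\end{Lemma}

\proof The components of $\theta$ commute, so they stabilize a full flag over
a finite extension of the function field of $X$. Take the closure of this
point in the flag bundle of $E$ and resolve its singularities. We obtain a
generically finite surjection onto $X$ over which $(E,\theta)$ has a
filtration with rank one quotients $(L_i,\tau_i)$. Pullback along it is
injective on rational cohomology. So we may assume that this filtration
exists on $X$. Then $\F$ has a filtration with quotients
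$\mathcal L_i=\mathcal S^{-1}(L_i,\tau_i)$.

The local lifts of $\F$ to $\Bp/t^2$ form a gerbe, with class
$a(\F)\in H^2(X,\mathcal{E}nd\,\F)$. By assumption $a(\F)=0$. The local lifts
of $\F$ together with its flag form a gerbe banded by the sheaf of
endomorphisms that preserve the flag. Its class maps to $a(\F)$, and also to
each $a(\mathcal L_i)$. The trace of such an endomorphism is the sum of its
diagonal entries. Hence
\begin{equation}
\sum_i a(\mathcal L_i)^k={\rm tr}\big(a(\F)^k\big)=0
\quad\mbox{in } H^{2k}(X,\Oh).
\end{equation}

The Teichm\"uller map gives a morphism of exact sequences
$$\begin{array}{ccccccccc}
0&\to&\Zp(1)&\to&\Oh^{\flat\times}&\to&\Oh^\times&\to&0\\
&&\downarrow&&\downarrow&&\|&&\\
0&\to&\Oh\cdot t&\to&(\Bp/t^2)^\times&\to&\Oh^\times&\to&0 .
\end{array}$$
The left arrow sends $\epsilon$ to $t$. So for a line bundle $\mathcal L$ the
class $a(\mathcal L)$ is the image of the Kummer class
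$c_1(\mathcal L)\in H^2(X,\Zp(1))$, up to a universal sign. Now
$$\mathcal L_i=(L_i\otimes\Oh)\otimes\mathcal S^{-1}(\OO,\tau_i).$$
The map $\tau\mapsto c_1(\mathcal S^{-1}(\OO,\tau))$ is a homomorphism from a
divisible group to a finitely generated $\Zp$-module, so it vanishes. Thus
$c_1(\mathcal L_i)=c_1(L_i)$. By (2) and (3) we get $\sum_i c_1(L_i)^k=0$.
\qed

\begin{Lemma}
Let $\M$ be a $\Bp$-local system on a simply connected smooth projective
variety $X$. If $\mathcal S(\M/t)$ is trivial, or if $\M$ has rank one, then
$\M$ is free.
\end{Lemma}

\proof By (2) we have $H^1(X,\Oh)=0$. So a basis of $\M/t$ lifts successively
to all $\M/t^k$, and then to $\M$. If $\M$ has rank one, then
$\mathcal S(\M/t)$ is trivial by Lemma 3.2 and Theorem 2.3 (ii). \qed

\begin{Lemma}
Let $X$ and $\M$ be as in Theorem 3.1. Let $g:Y\to X$ be either

\noindent (a) a birational morphism from a smooth projective variety, or

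\noindent (b) the inclusion of a smooth hypersurface of sufficiently large
degree, where $\dim X\geq2$.

\noindent If $g^*\M[1/t]$ is free, then so is $\M[1/t]$.
\end{Lemma}

\proof Put $\F=\M/t$ and $E=\mathcal S(\F)$. Let $E'$ be either $E$ or an
extension of Higgs bundles of ${\bf 1}$ by $E$. We claim that
\begin{equation}
{\rm Hom}({\bf 1},E')\longrightarrow{\rm Hom}({\bf 1},g^*E')
\end{equation}
is bijective. In case (a) this follows from $g_*\OO_Y=\OO_X$, since the
equation $\theta(s)=0$ can be checked generically.

In case (b) we take the degree so large that the groups
$$H^0(E'(-Y)),\quad H^1(E'(-Y)),\quad H^1(E'(-2Y)),\quad
H^0(E'\otimes\Omega^1_X(-Y))$$
vanish. It is enough to arrange this for $E$ and for $\OO$, so the bound does
not depend on $E'$. Then a section of $E'|_Y$ extends uniquely to a section
$s$ of $E'$. Suppose that $\theta(s)$ restricts to zero in
$E'|_Y\otimes\Omega^1_Y$. By the conormal sequence $\theta(s)|_Y$ lies in
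$H^0(E'(-Y)|_Y)=0$. So $\theta(s)$ lies in $H^0(E'\otimes\Omega^1_X(-Y))=0$.
This proves the claim.

By (4), an extension of ${\bf 1}$ by $E$ that splits on $Y$ splits on $X$.
Theorem 2.2 now shows that $H^i(X,\F)\to H^i(Y,g^*\F)$ is bijective for $i=0$
and injective for $i=1$. The five lemma and induction give
$H^0(X,\M/t^k)=H^0(Y,g^*\M/t^k)$ for all $k$. Hence $H^0(X,\M)=H^0(Y,g^*\M)$.

So there are sections $s_1,\dots,s_n$ of $\M$ which restrict to a basis of
$g^*\M[1/t]$. By Lemma 3.3 their determinant is an element of
$H^0(X,\det\M)\cong\bp$. It is non-zero on $Y$, and so it is a unit in
$B_{\rm dR}$. \qed

\noindent{\bf Proof of Theorem 3.1:} If $\dim X\geq3$, smooth ample
hypersurfaces are simply connected by the Lefschetz theorem. So Lemma 3.4 (b)
reduces us to $\dim X\leq2$. If $X$ is a curve, we pull back to $X\times\PP^1$
and afterwards restrict to a fibre. Thus we may assume that $X$ is a surface.
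Let $n$ be the rank of $\M$ and fix a very ample line bundle $\OO(1)$.

Consider pairs $(\pi,\M')$, where $\pi:X'\to X$ is a birational morphism of
smooth projective surfaces and $\M'$ is a $\Bp$-lattice in $\pi^*\M[1/t]$. Put
$$E'=\mathcal S(\M'/t),\qquad \overline E=(\pi_*E')^{\vee\vee}.$$
Then $\overline E$ is a Higgs bundle on $X$ which agrees with $E'$ outside
finitely many points of $X$. By Lemma 3.2 we have
$c_1(\overline E)=\pi_*c_1(E')=0$ in rational cohomology. Let $\mu$ and $r$ be
the slope and the rank of the maximal destabilizing Higgs subsheaf of
$\overline E$. We have $\mu\geq0$ and $n!\,\mu\in\mathbb Z$. So we can choose
$(\pi,\M')$ with $(\mu,r)$ lexicographically minimal.

\medskip
\noindent{\it Step 1: $\overline E$ is semistable.} Suppose that $\mu>0$. A
further blow-up does not change $\overline E$. We may thus assume that the
maximal destabilizing subsheaf comes from a Higgs subbundle $P\subset E'$ with
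locally free quotient $Q$. Let
$$0\to\mathcal P\to\M'/t\to\mathcal Q\to0$$
be the corresponding sequence of $\Oh$-modules. The kernel $\M''$ of
$\M'\to\mathcal Q$ is again a lattice, and there is an exact sequence
\begin{equation}
0\to\mathcal Q\stackrel{t}{\to}\M''/t\to\mathcal P\to0 .
\end{equation}
It corresponds to a sequence $0\to Q\to E''\to P\to0$ of Higgs bundles.

We compute slopes on $X$, disregarding finitely many points. Let $P''$ be the
maximal destabilizing Higgs subsheaf of $E''$. By minimality its slope is at
least $\mu$. Non-zero Higgs subsheaves of $Q$ have slope $<\mu$, and those of
$P$ have slope $\leq\mu$. Hence $P''\cap Q=0$ and $P''$ has slope $\mu$. By
minimality again it has rank $r$. So $P''\to P$ is injective and both sides
have the same rank and degree. It is therefore an isomorphism outside finitely
many points of $X$.

Let $Z\in|\OO(1)|$ be a smooth curve which avoids these points and those over
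which $\pi$ is not an isomorphism. Then (5) splits on $Z$. Let
$\M'''\subset\M''|_Z$ be the preimage of the image of a splitting. Locally
choose a basis $(e_i,f_j)$ of $\M'$ such that the $e_i$ lift a basis of
$\mathcal P$. Then $\M''$ has the basis $(e_i,tf_j)$, and $\M'''$ has a basis
of the form
$$\Big(e_i+t\sum_j a_{ij}f_j,\ t^2f_j\Big).$$
So $\M'''/t^2\M'|_Z$ is a locally free $\Bp/t^2$-module which lifts
$\mathcal P|_Z$. By Lemma 3.2 the degree of $P|_Z$ is zero. But this degree is
$r\mu>0$, a contradiction.

\medskip
\noindent{\it Step 2: $E'$ is trivial.} By Lemma 3.2 and Riemann--Roch,
$$\chi(E')=n\chi(\OO_X),\qquad
\chi(\overline E)=n\chi(\OO_X)-c_2(\overline E).$$
On the other hand
$$\chi(E')=\chi(\overline E)-{\rm length}(\overline E/\pi_*E')
-{\rm length}(R^1\pi_*E').$$
As $c_2(\overline E)\geq0$ by Theorem 2.3 (i), we conclude that
$c_2(\overline E)=0$ and $\pi_*E'=\overline E$. By Theorem 2.3 (ii) the Higgs
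bundle $\overline E$ is trivial. We obtain a map ${\bf 1}^n\to E'$ which is
generically an isomorphism. Its determinant is a non-zero section of a
numerically trivial line bundle, so it vanishes nowhere. Thus $E'$ is trivial.

The surface $X'$ is simply connected. So $\M'$ is free by Lemma 3.3, and
Lemma 3.4 (a) completes the proof. \qed

\section{The proof of Theorem 1.1}

We first study the sheaves $\Oh_y$ at the points with $t(y)\neq0$. In contrast
to $\Oh$, they behave like sheaves of constants. In the next two statements
$X$ is smooth and projective and $\V$ is a local system on $X$.

A section of $\V\otimes\Oh_y$ has a value at each geometric point of $X$, since
$R$, $R^\flat$ and $R_y$ have the same adic spectrum. The locus where this
value is non-zero is open. If the locus is empty then the section is zero,
because perfectoid rings are uniform. We normalize absolute values so that
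they are compatible with both tilting maps.

\begin{Lemma}
A section $v\in H^0(X,\V\otimes\Oh_y)$ which vanishes on a non-empty open
subset of $X$ is zero.
\end{Lemma}

\proof It suffices to show that $v$ vanishes at all points of $X(C)$. Any two
such points lie in the image of a smooth connected projective curve. So we may
assume that $X$ is a curve, which we view as a Berkovich space. Let $\Sigma$ be
the interior of the zero locus of $v$. It is non-empty, and we show that it is
closed.

Let $z$ be in the closure of $\Sigma$. Choose a connected affinoid
neighbourhood $U$ of $z$ on which $\V$ has a $\Zp$-lattice, and a connected
open neighbourhood $\Omega\subset U$ of $z$. The lattice defines a function
$\|v\|$ on $U$. Let $\varprojlim U_m={\rm Spa}(R,R^+)$ be an affinoid
perfectoid pro-finite \'etale covering of $U$ which trivializes the lattice
(\cite{S2} Prop.~4.8). On it $v=(v_1,\dots,v_n)\in R_y^n$, and
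$\|v\|=\max_i|v_i|$.

Let $\eta=|\varpi|^k$ for a pseudo-uniformizer $\varpi$ of $C^\flat$ and
$k\geq1$. By the approximation lemma (\cite{S1} Cor.~6.7), applied to $R_y$,
there are $g_i\in R^\flat$ with
$$\max(|v_i|,\eta)=\max(|g_i|,\eta).$$
Approximate $g_i^\sharp\in R$ to within $\eta$ by $h_i\in\OO(U_m)$, for large
$m$. Then the pullback of $\max(\|v\|,\eta)$ to $U_m$ is
$\max_i\max(|h_i|,\eta)$. Let $c_{ij}\in\OO(U)$ be the $j$-th coefficient of the
characteristic polynomial of $h_i$ over $\OO(U)$. Taking the maximum over the
fibres of $U_m\to U$ gives
$$\max(\|v\|,\eta)=\max_{i,j}\max\big(|c_{ij}|^{1/j},\eta\big)
\quad\mbox{on } U.$$

So $\log\max(\|v\|,\eta)$ is subharmonic on $\Omega$. A decreasing limit of
subharmonic functions on $\Omega$ is either subharmonic or identically
$-\infty$, and a subharmonic function is finite at all points of type $2$
(\cite{Th} \S\S 3.1, 3.4). Let $k\to\infty$. Since $\log\|v\|=-\infty$ on the
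non-empty open set $\Sigma\cap\Omega$, it is $-\infty$ on all of $\Omega$.
Hence $z\in\Sigma$. \qed

\begin{Proposition}
Suppose that $t(y)\neq0$. If $w_1,\dots,w_n\in H^0(X,\V\otimes\Oh_y)$ are
linearly independent over $C_y$, then their values are linearly independent
at some geometric point of $X$.
\end{Proposition}

\proof Consider first a torus
$T={\rm Spa}\,C\langle T_1^{\pm1},\dots,T_d^{\pm1}\rangle$. On its standard
perfectoid $\Zp^d$-covering the sections of $\Oh_y$ are
$$C_y\langle S_1^{\pm1/p^\infty},\dots,S_d^{\pm1/p^\infty}\rangle,
\qquad S_i=[T_i^\flat].$$
The $i$-th generator of $\Zp^d$ multiplies a monomial in which $S_i$ has
exponent $a$ by $[\epsilon^a](y)$. The logarithm of this factor is $a\,t(y)$,
which is non-zero for $a\neq0$. Hence
\begin{equation}
H^0(T,\Oh_y)=C_y .
\end{equation}

Let $r$ be the maximal rank of $(w_1,\dots,w_n)$ at a geometric point, and
suppose that $r<n$. After renumbering, $w_1,\dots,w_r$ are independent on a
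non-empty open set. This set contains an open subspace isomorphic to $T$, where
$d=\dim X$. Over $T$ these sections span a locally split submodule. The image of
$w_{r+1}$ in the quotient vanishes at every point, so it is zero. Thus
$w_{r+1}=\sum_{i\leq r}a_iw_i$ on $T$ with unique $a_i\in H^0(T,\Oh_y)$. By (6)
the $a_i$ lie in $C_y$. By Lemma 4.1 the relation holds on all of $X$, a
contradiction. \qed

\noindent{\bf Proof of Theorem 1.1:} Let $\V$ be a framed local system of rank
$n$. By \S 2 we have to show that there is exactly one system (1) which induces
the framing at $x_0$. Fix $I$ and put
$$N=H^0(X,\V\otimes\B_I).$$
By Theorem 2.1 this $B_I$-module is finitely generated. It is torsion-free and
therefore free. The perfectness in Theorem 2.1 also shows that
$$R\Gamma(X,\V\otimes\B_I)\otimes_{B_I}\bp
=R\varprojlim_k R\Gamma(X,\V\otimes\B_I/\xi_\infty^k).$$
Since $\bp$ is flat over $B_I$, we obtain
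\begin{equation}
N\otimes_{B_I}\bp=H^0(X,\V\otimes\Bp).
\end{equation}
For $\V=\Qp$ this shows that $H^0(X,\B_I)$ has rank one. It contains $B_I$ as a
direct summand, by restriction to $x_0$. So
\begin{equation}
H^0(X,\B_I)=B_I .
\end{equation}

For general $\V$, Theorem 3.1 and (7) show that $N$ has rank $n$ and that
$$\beta:N\otimes_{B_I}\B_I\longrightarrow\V\otimes\B_I$$
becomes an isomorphism over $\B_{\rm dR}$. The local system $\det\V$ is trivial,
because $\Qp^\times$ is residually finite and $X$ has no non-trivial connected
finite \'etale coverings. So by (8) the determinant of $\beta$ is a non-zero
element $\delta\in B_I$.

Let $y$ be a maximal ideal of $B_I$ with $t(y)\neq0$. The map
$$N/\xi_yN\longrightarrow H^0(X,\V\otimes\Oh_y)$$
is injective. By Proposition 4.2 the values of a basis of $N/\xi_yN$ are
independent at some point. Hence $\delta(y)\neq0$. It follows that $\delta$
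divides a power of $t$, so $\beta[1/t]$ is an isomorphism.

Let $\beta_0:N[1/t]\to B_I[1/t]^n$ be the fibre of $\beta[1/t]$ at $x_0$,
composed with the inverse of the framing. Put $\alpha_I=\beta\circ\beta_0^{-1}$.
This trivialization induces the framing at $x_0$. It is the only one that does,
because by (8) any two trivializations differ by a constant matrix. By this
uniqueness the $\alpha_I$ are compatible with restriction and with $\varphi$.
\qed

\noindent{\bf Proof of Corollary 1.2:} We may assume that $K'=K$. Let
$C=\mathbb C_p$. We have just seen that there is a unique system of isomorphisms
$$\V_{x_0}\otimes\B_I[1/t]\cong\V\otimes\B_I[1/t]$$
on $X_C$ which is the identity at $x_0$. By uniqueness it is Galois
equivariant. Its fibre at $x$ is an equivariant isomorphism between
$\V_{x_0}\otimes\OO$ and $\V_x\otimes\OO$ on $\FF_C\setminus\{\infty\}$,
meromorphic at $\infty$. This is the asserted isomorphism over $B_e$. The
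remaining assertions follow by extending scalars to $B_{\rm cris}$, $B_{\rm st}$
and $B_{\rm dR}$, and from the $p$-adic monodromy theorem. \qed

For the next section we record how to read off invariant tensors from the
period map. Let $\mathsf T$ be a finite direct sum of functors
$V\mapsto V^{\otimes a}\otimes(V^\vee)^{\otimes b}$.

\begin{Corollary}
Let $f:X\to\Gr_n^a$ be as in Theorem 1.1, with lattice $\Lambda$. A tensor
$w\in\mathsf T(\Qp^n)$ is fixed by the monodromy group of $f^*\mathbb U$ if and
only if the constant section $w$ of $\mathsf T(\B_{\rm dR}^n)$ lies in
$\mathsf T(\Lambda)$.
\end{Corollary}

\proof Put $\V=f^*\mathbb U$. If $w$ is fixed, it extends to a section of
$\mathsf T(\V)$. Its image under $\alpha^{-1}$ lies in $\mathsf T(\Lambda)$. By
(8) this image is constant, so it equals its value $w$ at $x_0$. Conversely, if
$w$ lies in $\mathsf T(\Lambda)$, then it is a section of
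$\mathsf T(\mathcal E_\Lambda)=\mathsf T(\V)\otimes\OO$. Thus it is a section of
$\mathsf T(\V)$. \qed

\section{The proof of Theorem 1.3}

We prove the implications (i) $\Rightarrow$ (ii) $\Rightarrow$ (iii)
$\Rightarrow$ (i) in turn.

\begin{Lemma}
The monodromy group of a local system on $\PP^1$ has no proper open normal
subgroup.
\end{Lemma}

\proof An open normal subgroup gives a connected Galois covering space
$Y\to\PP^1$ in de Jong's sense, with discrete Galois group (\cite{dJ} \S 2).
Locally on the Berkovich line, $Y$ is a disjoint union of finite \'etale
coverings. The Berkovich line is compact, locally connected, contractible and
of topological dimension one (\cite{B} \S\S 3.2, 4.2). So it has a finite
covering by connected open sets $U_i$ with empty triple intersections, such
that the components of $Y|_{U_i}$ are finite over $U_i$.

As $Y$ is Galois, these components are all isomorphic to one covering
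$Y_i\to U_i$, say of degree $d_i$. For the same reason, over a component of
$U_i\cap U_j$ both $Y_i$ and $Y_j$ are disjoint unions of copies of one and the
same finite covering. Put $d=\prod_i d_i$ and take $d/d_i$ copies of $Y_i$ over
$U_i$. These coverings are isomorphic on the overlaps, and there is no cocycle
condition. So they glue to a finite \'etale covering of $\PP^1$, which is
necessarily split. Hence all $d_i$ equal $1$. Then $Y$ is a connected
topological covering of a contractible space, and $Y=\PP^1$. \qed

For an isotropic almost simple group $\bG$ over $\Qp$ we use three standard
facts.
\begin{itemize}
\item The subgroup $\bG(\Qp)^+$ is open and of finite index in $\bG(\Qp)$
(\cite{BT} \S 6).
\item A subgroup of $\bG(\Qp)$ normalized by $\bG(\Qp)^+$ is central or
contains $\bG(\Qp)^+$ \cite{T}.
\item A non-compact open subgroup of $\bG(\Qp)$ contains $\bG(\Qp)^+$ \cite{P}.
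\end{itemize}

\begin{Proposition}
Let $H\subset GL_n(\Qp)$ be a closed subgroup without proper open normal
subgroups, and let $\bH$ be its Zariski closure. Then $\bH$ is connected and
perfect, it has no anisotropic simple quotient, and $H=\bH(\Qp)^+$.
\end{Proposition}

\proof Every continuous homomorphism from $H$ to a $p$-adic Lie group which is
discrete, abelian or compact is trivial. This gives the first three assertions,
because anisotropic simple groups have compact groups of points. In particular
the radical $\bU$ of $\bH$ is unipotent, and $\bG=\bH/\bU$ is semisimple with
isotropic almost simple factors $\bG_i$.

The Lie algebra of $H$ is an ideal in the perfect Lie algebra
$\h={\rm Lie}\,\bH$. Suppose that it is contained in a maximal ideal
$\mathfrak b$. Then the action of $H$ on $\h/\mathfrak b$ has open kernel, so it
is trivial. Hence $\bH$ acts trivially on the non-abelian simple algebra
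$\h/\mathfrak b$, which is absurd. Therefore $H$ is open in $\bH(\Qp)$.

Let $\overline H$ be the image of $H$ in $\bG(\Qp)$. Its image in
$\bG_i^{\rm ad}(\Qp)$ is open and non-compact, so it contains
$\bG_i^{\rm ad}(\Qp)^+$. Thus the open subgroup $\overline H\cap\bG_i(\Qp)$ is
normalized by $\bG_i(\Qp)^+$, and so it contains $\bG_i(\Qp)^+$. We conclude
that $\overline H\supset\bG(\Qp)^+$.

Let $L$ be the image of $H\cap\bU(\Qp)$ in the vector space
$W=\bU^{\rm ab}(\Qp)$. It is an open subgroup, stable under $\bG(\Qp)^+$. Let
$W_0$ be the largest vector subspace contained in $L$. Then $L/W_0$ is a lattice
in $W/W_0$. A unipotent one-parameter group that preserves a lattice acts
trivially. So $\bG$ acts trivially on $W/W_0$. As $\bH$ is perfect, this forces
$W_0=W$. Since $\bU(\Qp)$ is nilpotent with abelianization $W$, we get
$\bU(\Qp)\subset H$.

Hence $H$ contains the preimage of $\bG(\Qp)^+$, which is $\bH(\Qp)^+$. This
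subgroup is open and normal, so it equals $H$. \qed

By Lemma 5.1 and Proposition 5.2, a monodromy group on $\PP^1$ is determined by
its Zariski closure. The next proposition therefore gives the remaining
implication. The way in which a nilpotent matrix over $C$ controls the monodromy
in its proof is modelled on Sen's theorem \cite{Se}.

\begin{Proposition}
Let $\bH\subset GL_n$ be connected and perfect, without anisotropic simple
quotients. Then there is a framed local system on $\PP^1$ whose monodromy group
has Zariski closure $\bH$.
\end{Proposition}

\proof We start with the Gross--Hopkins line. Let $\Lambda^+$ be the completion
of the bundle $\OO(1/2)$ at $\infty$. The sublattices of colength one in
$\Lambda^+$ are parametrized by $\PP^1$. They define subsheaves of $\OO(1/2)$ of
rank $2$ and degree $0$. These contain no line bundle of positive degree, so
they are trivial bundles.

Identify the one at $x_0=0$ with $\OO^2$. Choose a basis $e_1,e_2$ of
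$\Lambda_0=(\bp)^2$ such that $\Lambda^+=\langle t^{-1}e_1,e_2\rangle$. Define
$\nu\in\mathfrak{sl}_2(\bp)$ by $\nu e_1=0$ and $\nu e_2=e_1$. In a suitable
coordinate the lattice at $z\in C\subset\PP^1(C)$ is
\begin{equation}
\Lambda_z=\langle e_1,\,e_2+\tilde z\,t^{-1}e_1\rangle
=\exp(\tilde z\,\nu/t)\,\Lambda_0 ,
\end{equation}
where $\tilde z\in\bp$ is any lift of $z$. All lattices of the family have the
same determinant. So locally on $\PP^1$ the family is $g\Lambda_0$, where
$g\in SL_2(\B_{\rm dR})$ is unique modulo $SL_2(\Bp)$.

Choose a Levi subgroup of $\bH$ and a non-zero nilpotent element in each simple
factor of its Lie algebra. The Jacobson--Morozov theorem, applied to the sum $e$
of these elements, gives a homomorphism $\iota:SL_2\to\bH$ with
$e\in d\iota(\mathfrak{sl}_2)$. The ideal generated by $e$ contains the Levi
subalgebra. Since $\h$ is perfect, this ideal is $\h$. The lattices
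$\iota(g)(\Bp)^n$ define a morphism
$$f_0:\PP^1\longrightarrow\Gr_n^a,\qquad f_0(0)=o .$$
Indeed, $\iota$ is a sum of symmetric powers of the standard representation, so
the associated bundles are trivial.

Now we move $f_0$. The $\bH(\Qp)$-conjugates of $e$ span an ideal, so $\h$ has a
basis $Z_1,\dots,Z_m$ of nilpotent elements. The morphism
$$\psi:\mathbb A^m\to\bH,\qquad
\psi(u)=\exp(u_1Z_1)\cdots\exp(u_mZ_m),$$
is \'etale at the origin, hence dominant. We write $\nu$ also for
$d\iota(\nu)\in\h\otimes\bp$, and denote reduction modulo $t$ by a bar. Let
$k_0\subset C$ be the field generated over $\Qp$ by the entries of $\bar\nu$.
The transcendence degree of $C$ over $\Qp$ is infinite. So there is
$a\in(\bp)^m$ such that the coordinates of $\bar a$ are algebraically
independent over $k_0$. For $s\in\Zp$ put
$$\gamma_s=\psi(sa)\in\bH(\bp),\qquad f_s=\gamma_sf_0 .$$

Since $\gamma_s$ is polynomial in $s$, the $f_s$ form a morphism
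$\underline{\Zp}\times\PP^1\to\Gr_n$. The preimage of $\Gr_n^a$ is open and
contains the quasi-compact set $\{0\}\times\PP^1$. So there is $s\neq0$ such
that $f_s$ maps into $\Gr_n^a$. We have $f_s(0)=o$. Let $\mathbf M$ be the
Zariski closure of the monodromy group of $f_s^*\mathbb U$. We show that
$\mathbf M=\bH$.

The group $\mathbf M$ is connected and perfect, by Lemma 5.1 and Proposition
5.2. By Chevalley's theorem a connected perfect subgroup of $GL_n$ is the
stabilizer of a tensor in some $\mathsf T(\Qp^n)$. A tensor fixed by $\bH$ is
fixed by $\gamma_s\iota(g)$. So Corollary 4.3 gives $\mathbf M\subset\bH$.

Let $w\in\mathsf T(\Qp^n)$ be a tensor with stabilizer $\mathbf M$. By Corollary
4.3 and (9),
$$\exp(-z\nu/t)\,\gamma_s^{-1}w\in\mathsf T\big((\bp)^n\big)
\quad\mbox{for all } z\in\mathbb Z .$$
This expression is a polynomial in $z$, so all its coefficients lie in
$\mathsf T((\bp)^n)$. The linear coefficient gives
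$\bar\nu\,\bar\gamma_s^{-1}w=0$. In other words,
$${\rm Ad}(\bar\gamma_s)\,\bar\nu\in{\rm Lie}(\mathbf M)\otimes C .$$

Let $\lambda$ be a $\Qp$-linear form on $\h$ which vanishes on
${\rm Lie}(\mathbf M)$. The polynomial
$u\mapsto\lambda({\rm Ad}(\psi(u))\bar\nu)$ has coefficients in $k_0$ and
vanishes at $s\bar a$. Hence it is zero. As $\psi$ is dominant, $\lambda$
vanishes on the span of the $\bH(C)$-orbit of $\bar\nu$. This span is an ideal
of $\h\otimes C$. It contains the image of a non-zero element of
$\mathfrak{sl}_2(C)$, hence the image of all of $\mathfrak{sl}_2(C)$, and hence
$e$. So $\lambda=0$, and $\mathbf M=\bH$. \qed

\noindent{\bf Proof of Theorem 1.3:} Lemma 5.1 gives (i) $\Rightarrow$ (ii), and
Proposition 5.2 gives (ii) $\Rightarrow$ (iii). If $\bH$ is as in (iii), then
the local system of Proposition 5.3 has monodromy group $\bH(\Qp)^+$, again by
Lemma 5.1 and Proposition 5.2. \qed

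\end{document}
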